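\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\newtheorem*{Main}{Main Theorem}
\numberwithin{equation}{section}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\La}{\Lambda}
\newcommand{\vp}{\varphi}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\wick}[1]{{:\!#1\!:}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[The $\vp^4_3$ Model on Globally Hyperbolic Space-Times]
{Local $S$-Matrices without Formal Power Series:\\
The $\vp^4_3$ Model on Globally Hyperbolic Space-Times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
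We give a non-perturbative construction of the scalar field with quartic
self-interaction, at arbitrary positive coupling, on all smooth
three-dimensional globally hyperbolic space-times. The construction takes
place in real time and uses neither symmetry nor analyticity of the metric.
On spatially compact backgrounds we prove that the regularized local
$S$-matrices, with the usual counterterms, converge strongly to unitary
operators on the Fock space of the free field. The limits satisfy
Bogoliubov's causal factorization, do not depend on the foliation used for
the regularization, and have the renormalized perturbation series as their
asymptotic expansion. By causality they determine a locally covariant net of
$C^*$-algebras on every globally hyperbolic background. The central estimate
states that, up to arbitrarily small powers of the cutoff, the interacting
evolution creates neither many particles nor high time frequencies.
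\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Perturbative quantum field theory on curved space-time is well understood.
Brunetti and Fredenhagen \cite{BF} carried the method of Epstein and Glaser
\cite{EG} over to globally hyperbolic manifolds, and showed that local
$S$-matrices obeying
\begin{equation}\label{E:causal}
S(f_1+f_2+f_3)=S(f_1+f_2)S(f_2)^{-1}S(f_2+f_3),\qquad
\supp f_1\cap J^-(\supp f_3)=\emptyset,
\end{equation}
determine the net of local observables without an adiabatic limit. Hollands
and Wald \cite{HW} made the renormalization local and covariant, and the
outcome is a functor in the sense of \cite{BFV}. All these objects are formal
power series. Whether an actual quantum field theory stands behind them is a
question which \cite{BF} raises and sets aside.

We answer it for the quartic interaction in three dimensions. This model
needs an infinite mass renormalization, and its Hamiltonian does not exist on
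Fock space. We prove the following.

\begin{Main}
For every $\lambda>0$ the scalar field with self-interaction $\lambda\vp^4$
exists, without cutoffs, as a causal, locally covariant quantum field theory
on all smooth three-dimensional globally hyperbolic space-times. Its
$C^*$-algebras are generated by unitary local $S$-matrices which obey
\eqref{E:causal}. These are strong limits of the regularized $S$-matrices on
the Fock space of the free field, and the renormalized perturbation series is
their asymptotic expansion.
\end{Main}

The precise statements are Theorem~\ref{T:S} and Theorem~\ref{T:net}.

Let us recall what was known. In two dimensions Wick ordering removes all
divergences. There one has Bogoliubov's $S$-matrix \cite{WMB,BFR}, models
with variable coefficients \cite{Dim}, and models on de~Sitter space
\cite{FHN,BJM,CFM}. In three dimensions the Hamiltonian was renormalized by
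Glimm \cite{Gl} and bounded below by Glimm and Jaffe \cite{GJ}. The theory on
Minkowski space was then obtained by Euclidean methods \cite{FO,MS}, see also
\cite{BG,GH}. Bailleul, Dang, Ferdinand and T\^o \cite{BDFT} constructed the
Euclidean measure on compact Riemannian three-manifolds; they list its Wick
rotation as an open problem, even for static metrics. In real time, Buchholz
and Fredenhagen \cite{BuF} define $C^*$-algebras in any dimension by imposing
\eqref{E:causal} on abstract generators, which leaves the existence of
physical representations open. Closest to our work is that of Pinamonti
\cite{Pin}. He regularizes the $\vp^4_3$ $S$-matrix on Minkowski space much
as we do and takes weak limit points, whose uniqueness and unitarity remain
undecided. To our knowledge, no interacting model in more than two dimensions
has been obtained as a limit of cutoff theories on general Lorentzian
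backgrounds.

Where does the difficulty lie? A time dependent smooth metric has no
Euclidean section, so there is no functional measure. Energy is not
conserved, and one cannot control it by Gronwall's inequality, because the
time derivative of the Hamiltonian is not bounded by the Hamiltonian
uniformly in the cutoff. Finally, a cutoff which preserves unitarity in an
evident way singles out a foliation and violates causality. Both defects must
be shown to disappear.

Our approach rests on the observation that the model is super-renormalizable,
so that convergence should take place at a power rate in the cutoff $\La$.
A priori bounds may therefore lose arbitrarily small powers of $\La$. We
lower the cutoff from $\La$ to $K=\La^\theta$ by a unitary dressing. With
cutoff $K$, the time derivative of the Hamiltonian is bounded by the
Hamiltonian plus a constant of order $K$. This gives an energy estimate for
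all time derivatives of the state, and an estimate of Agmon type then bounds
all moments of the particle number. Since $\theta$ is arbitrary, these bounds
allow us to differentiate the $S$-matrix with respect to the cutoff or to the
foliation. Only one graph survives, and it is cancelled by the mass
counterterm in the first case and by parity in the second.

Several ingredients are borrowed. Dressing goes back to \cite{Gl}. We use it
as a flow in the manner of \cite{GW}, with a generator obtained by time
averaging as in \cite{HaW}. The norms for kernels are those of \cite{DNY}.
The stability estimate is a fixed-time version of the decomposition into a
Gaussian field and a regular shift in \cite{BG}, and the proof of causality
follows the pattern of \cite{LR}.

Section~2 describes the free field and the regularization. Section~3 contains
the operator estimates, Section~4 the dressing and Section~5 the a priori
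bound. The cutoff is removed in Section~6, causality is proved in Section~7,
and Section~8 constructs the net on arbitrary backgrounds. Section~9 lists
what remains open.

\section{Free Fields and the Regularized $S$-Matrix}

A \emph{temporal function} is a smooth function with time-like gradient which
increases towards the future. It is called \emph{Cauchy} if its level sets
are Cauchy surfaces. Every globally hyperbolic space-time has a Cauchy
temporal function, and every smooth space-like Cauchy surface is a level set
of one \cite{BS}.

Until the end of Section~7 we assume that the three-dimensional space-time
$M$ has compact Cauchy surfaces, and we fix a Cauchy temporal function $t$.
Then $M=\mathbb R\times\Sigma$ with metric $\nu^2dt^2-\gamma_t$. We write
$\Delta_t$ for the Laplacian of $\gamma_t$, and $d\vol=dt\,d\vol_t$ for the
space-time volume, so that $d\vol_t$ includes the lapse $\nu$. Time always
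ranges over a compact interval $[t_{\rm in},t_{\rm out}]$ which contains the
supports of all couplings in its interior. We use the pseudodifferential and
semiclassical calculus on $\Sigma$ \cite{Tay,Zw} without further comment.

\subsection{The free field}
Let $\vp$ be the real Klein--Gordon field, with any mass and curvature
coupling, and let $\omega$ be a pure quasi-free Hadamard state with cyclic
vector $\Omega$. Fix an auxiliary metric on $\Sigma$ with volume $dx$ and
Laplacian $\Delta$, and put
\[
\fh=L^2(\Sigma,dx),\qquad b=(1-\Delta)^{1/2}.
\]
On the Fock space over $\fh$ we have the annihilation operators
$a=(q+ip)/\sqrt2$, the number operator $N$, and $H_*=d\Gamma(b)$.

\begin{Lemma}\label{L:free}
The GNS space of $\omega$ can be identified with this Fock space in such a
way that, in the Schr\"odinger picture,
\[
\vp(t,\cdot)=k(t)q,\qquad H_0(t)=d\Gamma(h(t)).
\]
Here $k$ and $h$ are smooth families of real, invertible, elliptic
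pseudodifferential operators of orders $-1/2$ and $1$, and $h$ is positive
with principal symbol $\nu|\xi|_{\gamma_t}$.
\end{Lemma}
\begin{proof}
Multiply $\vp$ by a smooth positive function, which is absorbed into $k$ at
the end. The field equation then becomes $\ddot\vp+A(t)\vp=0$, with $A$ real
and symmetric on $\fh$ and with $\dot\vp$ as canonical momentum. By
\cite{Ju,GOW}, and since the two-point functions of Hadamard states differ by
smooth kernels, $\Omega$ is annihilated at each time by $\dot\vp-(y+ir)\vp$.
Here $y,r$ are smooth families of real symmetric pseudodifferential operators
of orders $0$ and $1$, and $r>0$ has the principal symbol of $A^{1/2}$.
Differentiation of this condition gives
\[
\dot y+y^2-r^2+A=0,\qquad \dot r+yr+ry=0 .
\]
Solve $\dot k=yk$ with $k(0)=r(0)^{-1/2}$. The second equation gives
$kk^{T}=r^{-1}$. Thus $q=k^{-1}\vp$ and $p=k^T(\dot\vp-y\vp)$ are canonical,
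and $q+ip$ annihilates $\Omega$. With $h=(k^Tk)^{-1}$ we find $\dot q=hp$,
and the first equation gives $\dot p=-hq$.
\end{proof}

Consequently $H_0$ is comparable with $H_*$, we have
$\pm\partial_t^iH_0\le C_iH_*$, and the free evolution preserves the domains
of all powers of $H_*$.

\subsection{The regularization}
Fix an even smooth function $\chi$ with support in $[-1,1]$ and equal to $1$
on $[-\frac12,\frac12]$. On each leaf we put $\vp_\La=J\vp$, where
\[
J=\frac1{2\pi}\int\widehat\chi(s)\,\chi(\La^{-1/10}s)
\cos\bigl(s\sqrt{-\Delta_t}/\La\bigr)\,ds .
\]
This operator differs from $\chi(\sqrt{-\Delta_t}/\La)$ by a kernel which is
$O(\La^{-\infty})$ with all derivatives. By finite propagation speed it has
range $\La^{-9/10}$ and depends only on the geometry within that range.

Let $w$ be the restriction to the diagonal of the difference between the
two-point function of $\omega$ and the local Hadamard parametrix \cite{HW},
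and let $c_\La=\omega(\vp_\La^2)-w$. Up to $O(\La^{-\infty})$ this function
does not depend on $\omega$. For real test functions $g,j$ define
\begin{equation}\label{E:v}
v(x,z)=\chi(\La^{-3/5}z)\Bigl[g\,(z^4-6c_\La z^2)
+\frac3{\pi^2}\,g^2\log\La\;z^2-jz\Bigr]
\end{equation}
and, in the interaction picture,
\begin{equation}\label{E:S}
S_\La(g,j)=T\exp\Bigl(-i\int v(x,\vp_\La(x))\,d\vol(x)\Bigr).
\end{equation}
The bracket contains the standard counterterms. The first factor makes the
interaction bounded, so that the Dyson series converges in norm to a unitary
operator. It will turn out to have no other effect.

\begin{Def}
A coupling $g$ is \emph{admissible} if $g=\alpha(t)\beta$. Here $\beta$ is a
smooth positive function on $M$, and $\alpha\ge0$ is a test function on
$\mathbb R$ which is first nondecreasing, then nonincreasing, and satisfies
\begin{equation}\label{E:alpha}
|\alpha^{(n)}|\le C_n\,\alpha\,(1+|\log\alpha|)^{C_n}\qquad\text{for all }n.
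\end{equation}
\end{Def}

The usual bump functions built from $e^{-1/t}$ satisfy \eqref{E:alpha}. Hence
an admissible coupling can agree with any given positive function on any
given compact set.

\begin{Thm}\label{T:S}
Let $g$ be admissible and let $j$ be a real test function.
\begin{itemize}
\item[\bf S1.] {\bf Existence}. There are real numbers $\vartheta_\La(g)$,
independent of $j$, such that $e^{i\vartheta_\La(g)}S_\La(g,j)$ converges
strongly, as $\La\to\infty$, to a unitary operator $S(g,j)$.
\item[\bf S2.] {\bf Independence of the foliation}. Let $t'$ be a Cauchy
temporal function such that $t'-t$ has compact support in $\{g>0\}$. Then $t$
and $t'$ give the same $S(g,j)$, up to a phase which is independent of $j$.
\item[\bf S3.] {\bf Perturbation theory}. Let $\psi$ lie in the domain of all
powers of $H_*$. The Taylor coefficients at $\lambda=0$ of
$S_\La(\lambda g,j)\psi/\langle\Omega,S_\La(\lambda g,0)\Omega\rangle$
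converge as $\La\to\infty$, with or without the first factor in \eqref{E:v}.
Their limits, which form the renormalized perturbation series, give the
asymptotic expansion of
$S(\lambda g,j)\psi/\langle\Omega,S(\lambda g,0)\Omega\rangle$ as
$\lambda\downarrow0$.
\item[\bf S4.] {\bf Causality}. Let $f_i=(g_i,j_i)$ be such that the four
couplings in \eqref{E:causal} are admissible. Then \eqref{E:causal} holds up
to a phase, and the phase is $1$ if $g_1=0$ or $g_3=0$.
\end{itemize}
\end{Thm}

The numbers $\vartheta_\La(g)$ are the vacuum energy counterterms.

\subsection{Conventions}
We write $x\lesssim y$ if $x\le C_\delta\La^\delta y$ for every $\delta>0$.
A quantity is \emph{negligible} if it is $O(\La^{-n})$ for every $n$.
Constants $C$ and $c>0$ do not depend on $\La$. Vectors may depend on $\La$,
and $\alpha$ may be multiplied by a $\La$-dependent number $\lambda\in[0,1]$.
All estimates are therefore uniform in $\lambda$. By \eqref{E:alpha},
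\[
|\alpha^{(n)}|\lesssim\bar\alpha:=\alpha+\La^{-1}.
\]
Without the first factor in \eqref{E:v}, and up to a real function of time
which is independent of $j$, the Hamiltonian is $H=H_0+V+Y$, where
\[
V=\int g\,\wick{\vp_\La^4}\,d\vol_t,\qquad
Y=\int\bigl(\mu\,\wick{\vp_\La^2}-j\vp_\La\bigr)d\vol_t,\qquad
\mu=6gw+\frac3{\pi^2}g^2\log\La .
\]
We have $\|\vp_\La(x)^n\psi\|\le C_n\La^{n/2}\|(1+N)^{n/2}\psi\|$, whereas
the truncation sets in at $\La^{3/5}/2$. Its effect is thus negligible on
vectors with $\|(1+N)^n\psi\|\lesssim1$ for all $n$.

\section{Power Counting for Operators}

\subsection{Weighted particle numbers}
Fix $K\in[1,\La]$ and a number $G$ which is either $1$ or a power of two
comparable with $K^{1/100}$. On the finitely many modes with $b<G$ put
$q'=Gq$ and $p'=p/G$. Leave the other modes unchanged, and let $a'$ be the
corresponding annihilation operators. We define
\[
\cN=1+d\Gamma'(\mathsf n),\qquad \mathsf n=\min(b/K,1),\qquad \rho=1+K/G .
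\]
For $K=G=1$ this is $1+N$. The choice $G>1$ expresses the fact that a quartic
potential confines the lowest modes more strongly than the free energy does.
A vector is \emph{tame} for $\cN$ if $\|\cN^n\psi\|\lesssim1$ for all $n$.
For operators we put $\nn B=\|B\cN^{-3}\|$.

Let $\mathsf w\in\fh^{\otimes d}$, and let $I|I'$ be a partition of the
factors. Then $\|\mathsf w\|_{I|I'}$ is the norm of $\mathsf w$ as an
operator $\fh^{\otimes I'}\to\fh^{\otimes I}$. The partition is \emph{proper}
if neither side is empty. Kernels of normal ordered monomials in $a',a'^*$
are always \emph{weighted}, which means that $\mathsf n^{-1/2}$ is applied to
each factor. We use four elementary facts.

\begin{itemize}
\item[\bf F1.] {\bf Norms}. A polynomial $B$ of degree $d$ changes $\cN$ by
at most $d$. Cutting the spectrum of $\cN$ into unit intervals, one sees that
$\|\cN^sB\cN^{-s-r}\|$ and $\|[\cN,B]\cN^{-r}\|$ are at most
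$C\|B\cN^{-r}\|$. If $B$ is a normal ordered monomial with creators $I$,
annihilators $I'$ and kernel $\mathsf w$, then
$\|B\cN^{-d/2}\|\le C\|\mathsf w\|_{I|I'}$.

\item[\bf F2.] {\bf Contractions}. Let $\mathsf w$ arise from
$\mathsf w_1,\mathsf w_2$ by contracting a set $I_c$ of factors. Then
\[
\|\mathsf w\|_{I_1\cup I_2|I_1'\cup I_2'}\le
\|\mathsf w_1\|_{I_1|I_1'\cup I_c}\|\mathsf w_2\|_{I_2\cup I_c|I_2'},
\]
since the left side is the norm of a composition of operators. The same holds
with $1$ and $2$ interchanged. By choosing between the two inequalities we
can place any one uncontracted factor opposite to $I_c$. Contracted factors
need not be weighted.

\item[\bf F3.] {\bf Comparison}. Let $G>1$. Tameness for $1+N$ implies
tameness for $\cN$, and this implies tameness for the weight with parameters
$(K^2,1)$. Indeed, on the modes $b\ge G$ the three weights commute and are
ordered in this way. On the other modes each weight is, in terms of the
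operators of the preceding one, a quadratic polynomial whose weighted kernel
has Hilbert--Schmidt norm $O(G^4/K)$, and {\bf F1} applies. In the same way
$\|N^n\cN^{-n}\|\le C_nK^{2n}$ for either choice of $G$.

\item[\bf F4.] {\bf Free Hamiltonian}. Let $h^>$ be the compression of $h$ to
the modes $b>K$. Then $d\Gamma(h^>)$ commutes with $\cN$, and
\[
\|(H_0-d\Gamma(h^>))\cN^{-1}\|\le C\La^C,\qquad
\|[\cN,H_0]\cN^{-1}\|\le CK .
\]
In fact the weighted kernel of $h-h^>$ has norm $O(K)$. The passage from $a$
to $a'$ adds a number and a quadratic term. The unweighted kernel of this
term, multiplied by $b$ on either side, has Hilbert--Schmidt norm $O(G^5)$.
As $\mathsf n\le b/K$, its commutator with $\cN$ is bounded by $CG^5\cN$.
\end{itemize}

\subsection{Vertices}
A \emph{leg of scale} $L\in[1,\La]$ is a smooth family of operators
$\kappa(t)$ with
\begin{equation}\label{E:leg}
\|\partial_t^i\kappa\|_{H^\sigma\to H^{\sigma'+1/2}}\le
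C_{i,\sigma,\sigma'}L^{\sigma'-\sigma}\qquad\text{for }\sigma'\ge\sigma .
\end{equation}
It is a \emph{shell leg} if \eqref{E:leg} holds for all $\sigma,\sigma'$ and
if $\kappa\,\chi(h/c_0L)$ is $O(L^{-\infty})$ in these norms, where $c_0>0$
is small and fixed. The operators $k\chi(b/L)$ and $Jk$ are real legs of
scales $L$ and $\La$. Their derivatives with respect to $\log L$ and
$\log\La$ are shell legs, and so is $Jk-k\chi(b/\La)$, because their
semiclassical wave front sets are compact and avoid the zero section. If
$\kappa$ is a leg or a shell leg, so is $\kappa e^{-ish}$, with constants
which grow polynomially in $L|s|$.

Put $\vp_\kappa=(\kappa a+\bar\kappa a^*)/\sqrt2$. A \emph{vertex of scale}
$L$ is an operator
\[
\int f(t,x)\,\wick{\vp_{\kappa_1}(x)\cdots\vp_{\kappa_d}(x)}\,dx,\qquad
d=2\text{ or }4,
\]
with legs of scale $L$ and with $|\partial_t^if|\lesssim1$ for all $i$. A
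coefficient $g$ or $\mu$ contributes an additional factor $\bar\alpha$ to the
bounds below.

For $\ell=1,2,4,\dots$ let $P_\ell$ be the projection onto
$\ell\le b<2\ell$. From \eqref{E:leg} and
$\|u\|_\infty^2\le C\|u\|_{L^2}\|u\|_{H^2}$ we obtain
\begin{equation}\label{E:bern}
\|\kappa P_\ell\|_{L^2\to L^2}\le C\ell^{-1/2},\qquad
\|\kappa P_\ell\|_{L^2\to L^\infty}\le C\ell^{1/2}.
\end{equation}
There is an extra factor $(L/\ell)^n$ for every $n\ge0$, and for every real
$n$ in the case of a shell leg. Up to negligible terms we may therefore
assume that $\ell\lesssim L$ on every leg and $\ell\gtrsim L$ on a shell leg.
Sums over the $\ell$'s cost only logarithms.

We normal order a vertex with respect to $a'$ and insert a projection
$P_{\ell_i}$ on each leg. The resulting terms are called \emph{blocks}. Legs
which have been paired by the reordering are called \emph{dummy}. They belong
to neither side of a partition and are assigned $\ell_i=1$. Put
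\[
m(\ell)=\max(\ell,K)^{1/2}\quad(\ell\ge G),\qquad
m(\ell)=K^{1/2}/G\quad(\ell<G).
\]
This function is nondecreasing, and for $L\ge K$ and $\ell\lesssim L$ it
satisfies
\begin{equation}\label{E:m}
m(\ell)^2\lesssim L,\qquad m(\ell)^2/\ell\le\rho .
\end{equation}

\begin{Lemma}\label{L:block}
Consider a vertex of scale $L\ge K$. If $G>1$, assume that its legs have the
form $\kappa e^{-ish}$ with $\kappa$ real. Then its blocks and their time
derivatives satisfy
\[
\|\mathsf w\|_{I|I'}\lesssim\frac{\prod_im(\ell_i)}{\ell_I\,\ell_{I'}},
\]
where $\ell_I$ is the largest frequency in $I$ and $\ell_\emptyset=1$. On an
unweighted factor $m(\ell_i)$ may be replaced by $\ell_i^{1/2}$. The
constants grow polynomially in $L|s|$.
\end{Lemma}
\begin{proof}
Consider the map $\fh^{\otimes I}\to L^2(\Sigma)$ which applies the legs in
$I$ and restricts to the diagonal. Use the first bound in \eqref{E:bern} on
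the leg of highest frequency and the second on the others. This shows that
the norm of the map is at most
\begin{equation}\label{E:diag}
C\,\ell_I^{-1}\prod_{i\in I}\ell_i^{1/2}.
\end{equation}
The kernel is the product of the transpose of this map, of multiplication by
$f$, and of the corresponding map for $I'$. The weight turns $\ell^{1/2}$
into $\max(\ell,K)^{1/2}$. This proves the claim for $G=1$.

If $G>1$, the passage to $a'$ replaces a leg $\tilde\kappa=\kappa e^{-ish}$
by $G^{-1}\Re\tilde\kappa+iG\Im\tilde\kappa$ on the modes $b<G$. Now
$\Im\tilde\kappa=-\kappa\sin(sh)$ satisfies \eqref{E:bern} with an extra
factor $|s|\ell\le L|s|G/K$. Since $G^3\le CK$, the new leg gains a factor
$1/G$ on these modes. A pair of dummy legs contributes the difference of two
covariances of the modes $b<G$. This is $O(G)$, hence $O(m(1)^2)$.
\end{proof}

Let $W$ be a quartic vertex of scale $L$ with a shell leg. Define $\varrho$
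by $\int\varrho(s)e^{iEs}ds=\chi(10E/c_0)$, and let $F$ be the rapidly
decreasing function with $F'=\delta-\varrho$. At each fixed time put
\begin{equation}\label{E:X}
X=\int F(Ls)\,e^{isH_0}We^{-isH_0}ds,\qquad
W^\circ=\int L\varrho(Ls)\,e^{isH_0}We^{-isH_0}ds .
\end{equation}
An integration by parts gives
\begin{equation}\label{E:homol}
W+i[H_0,X]=W^\circ .
\end{equation}

\begin{Lemma}\label{L:comm}
Let $V'$ and $W$ be quartic vertices of scale $L\ge K$, with real legs if
$G>1$, and let $W$ have a shell leg. The following bounds hold together with
all time derivatives.
\begin{itemize}
\item[$(a)$] $\nn{W^\circ}\lesssim G^2$.
\item[$(b)$] All partition norms of $X$ are $\lesssim1$. They are
$\lesssim(\rho/L)^{1/2}$ for proper partitions and for blocks with dummy
legs. Let $B$ be a polynomial of degree at most four whose partition norms
are all $\lesssim1$. Then its commutator with any sum of monomials of $X$ is
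a number plus a term with $\nn\cdot\lesssim(\rho/L)^{1/2}$.
\item[$(c)$] The number $c'=\langle\Omega,i[V',X]\Omega\rangle$ satisfies
$|c'|\lesssim L$ and $\nn{i[V',X]-c'}\lesssim\rho$.
\item[$(d)$] Let $K=G=1$. In $W^\circ$, in $X$, and in the single and double
contractions of $[V',X]$, the terms with an uncontracted leg of frequency at
most $\ell$ have $\nn\cdot\lesssim(\ell/L)^{1/2}$. In the triple contraction,
and in a quadratic vertex, the terms with uncontracted frequencies
$\ell\le\ell'$ have $\nn\cdot\lesssim(\ell/\ell')^{1/2}$.
\end{itemize}
\end{Lemma}
\begin{proof}
$(a)$ Up to $O(L^{-\infty})$ the shell leg lives on $h\ge c_0L/2$. Split each
of the other legs with $\chi(10h/c_0L)$ into a low and a high part, and
expand into creators and annihilators. Suppose that the shell leg is a
creator and all annihilators are low, or conversely. Then the monomial
changes $H_0$ by at least $c_0L/5$, and the average in \eqref{E:X} vanishes.
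Each remaining monomial has a creator and an annihilator of frequency
$\gtrsim L$. By the proof of Lemma~\ref{L:block} its norm is
$\lesssim L^{-2}\prod\max(\ell_i,K)^{1/2}\lesssim1$. The passage to $a'$
costs at most a factor $G$ on each of the two other legs.

$(b)$ The integral in \eqref{E:X} gives a factor $1/L$, and the side
containing the shell leg gives another one. If $\ell$ is the largest
frequency on the other side, the norm is therefore
$\lesssim L^{-2}\ell^{-1}\prod m(\ell_i)$. By \eqref{E:m} this is always
$\lesssim1$. It is $\lesssim L^{-1/2}m(\ell)/\ell\le(\rho/L)^{1/2}$ if the
partition is proper, and likewise if there is a dummy leg. In the commutator,
either all legs of the monomial of $X$ are contracted or one of them is not.
In the first case we obtain a number, or the monomial has dummy legs. In the
second case {\bf F2} lets us use a proper partition of $X$.

$(c)$ Consider a term with $r$ contractions, and let $\ell_c$ be the largest
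contracted frequency. The contracted legs contribute at most $\ell_c^r$ to
the numerator in Lemma~\ref{L:block}. The products below run over the
uncontracted legs.

For $r=1$ let $\ell$ be the largest uncontracted frequency of $V'$, and place
this leg opposite to the contraction. Then $V'$ contributes $\ell\ell_c$ to
the denominator and $X$ contributes $L^2$. The norm is
\begin{equation}\label{E:r1}
\lesssim L^{-2}\ell^{-1}\prod m(\ell_i)\lesssim
L^{-1/2}m(\ell)^3/\ell\lesssim\rho .
\end{equation}
For $r=2,3$ let $\ell$ be the largest of all uncontracted frequencies, and
place this leg opposite to the contractions. Its vertex contributes
$\ell\ell_c$ to the denominator, and the other vertex at least $\ell_c$. The
norm is
\begin{equation}\label{E:r2}
\lesssim L^{r-3}\ell^{-1}\prod m(\ell_i)\lesssim
L^{r-3}m(\ell)^{8-2r}/\ell\lesssim\rho .
\end{equation}
For $r=4$ we obtain a number which is $\lesssim L^{-1}\ell_c^2\lesssim L$.
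Since $\Omega$ is tame by {\bf F3}, the difference between this number and
$c'$ is $\lesssim\rho$.

$(d)$ Now $m(\ell)=\ell^{1/2}$. The claims follow from the product bounds in
the proofs of $(a)$ and $(b)$, from the first bounds in \eqref{E:r1} and
\eqref{E:r2}, and from Lemma~\ref{L:block}.
\end{proof}

Lemma~\ref{L:block} and \eqref{E:m} also give, with all time derivatives,
\begin{equation}\label{E:Y}
\nn Y\lesssim\bar\alpha\rho+K^{1/2}.
\end{equation}
For $K=G=1$ all partition norms of $Y$ are $\lesssim1$.

\subsection{Stability}
The sign of the coupling enters through the next lemma. Put
\[
U_K=\int\beta\,\wick{(k\chi(b/K)q)^4}\,d\vol_t ,
\]
and let $\langle\cdot\rangle$ denote the expectation in a unit vector.

\begin{Lemma}\label{L:stab}
For every $\varepsilon>0$ there is a number $E_0\lesssim K$ such that
$U^+=U_K+\varepsilon H_*+E_0$ satisfies
\[
U^+\ge0,\qquad \pm\partial_tU_K\le CU^+,\qquad
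\pm\partial_t^iU_K\lesssim U^+\quad(i\ge0).
\]
For $G\le K/2$ we also have
$\langle\|1_{b<G}\,q\|^2\rangle\le C\bigl(G^2+G\langle U^+\rangle^{1/2}\bigr)$.
\end{Lemma}
\begin{proof}
Represent the vector as a function $\psi$ on Gaussian space. Only the
finitely many coordinates $q_i$ with $b\le K$ matter. We couple their
distribution under $|\psi|^2$ with the Gaussian one, $q=\xi+z$, by
transporting $q_i$ monotonically, conditionally on $q_1,\dots,q_{i-1}$. The
one-dimensional inequalities of Talagrand \cite{Tal} and Gross \cite{Gr}
give $\mathbb E z_i^2\le\|\partial_i\psi_i\|^2$, where $\psi_i^2$ is the
density of $(q_1,\dots,q_i)$. Since $\psi_i$ is the $L^2$ norm of $\psi$ in
the remaining variables, this is at most
$\|\partial_i\psi\|^2=2\|a_i\psi\|^2$. Hence
\[
\mathbb E Z^2\le2\langle H_*\rangle,\qquad Z=\|b^{1/2}z\| .
\]
Put $u=k\chi(b/K)z$. Then $\|u\|_{H^{1+\delta}}\le CK^\delta Z$ for
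$\delta\ge0$.

The operator $U_K$ and its time derivatives are finite sums of vertices with
smooth coefficients and legs $Tk\chi(b/K)$, where $T$ is real and of order
zero. Such $T$ are bounded on all $W^{s,p}$ with $1<p<\infty$. Insert
$q=\xi+z$, and let $\Xi_r$ denote a Wick product of $r$ Gaussian factors. The
term with $\Xi_4$ has mean zero. The term without Gaussian factors is
$O(\|u\|_4^4)$, and for $U_K$ itself it is at least $c\|u\|_4^4$. By the
fractional Leibniz rule \cite{Tay} and by
$\|u\|_{W^{1/2,8/3}}^2\le C\|u\|_{H^1}\|u\|_4$, the other terms are bounded
by constants times
\begin{gather*}
\|\Xi_3\|_{H^{-1-\delta}}\|u\|_{H^{1+\delta}},\qquad
\|\Xi_2\|_{W^{-1-\delta,4}}\|u\|_{H^{1+\delta}}\|u\|_4,\\
\|\Xi_1\|_{W^{-1/2,8}}\|u\|_{H^1}^{1/2}\|u\|_4^{5/2}.
\end{gather*}
By \eqref{E:diag} we have
$\mathbb E|\Xi_r(f)|^2\lesssim K^{r-2}\|f\|_2^2$ for $r=2,3$. The kernel of
$b^{-1-\delta}$ is square integrable in one variable, uniformly in the other.
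By \eqref{E:bern}, $(b^{-1/2}\Xi_1)(x)$ has variance $\lesssim1$. Gaussian
hypercontractivity now yields
\[
\mathbb E\|\Xi_3\|^2_{H^{-1-\delta}}\lesssim K,\qquad
\mathbb E\|\Xi_2\|^4_{W^{-1-\delta,4}}+
\mathbb E\|\Xi_1\|^8_{W^{-1/2,8}}\lesssim1 .
\]
By Young's inequality, and since $\delta$ is arbitrary, the three mixed terms
have mean at most $\varepsilon'\mathbb E(Z^2+\|u\|_4^4)+E'$. Here
$\varepsilon'>0$ is at our disposal and $E'\lesssim K$. For a suitable $E_0$
it follows that
\[
\langle U^+\rangle\ge c\bigl(\mathbb E\|u\|_4^4+\langle H_*\rangle+E_0\bigr),
\]
and the first three claims follow. For the last one, note that
$1_{b<G}z=1_{b<G}k^{-1}u$ has norm at most $CG^{1/2}\|u\|_4$, and that there
are $O(G^2)$ modes with $b<G$.
\end{proof}

We fix $\varepsilon$ so small that $\varepsilon\alpha H_*\le\frac12H_0$ at
all times.

\section{Dressing down to a Low Frequency}

We join the cutoff $1$ to the cutoff $\La$ by a path of real legs. For
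$0\le\tau\le\log\La$ let $\kappa_\tau=k\chi(e^{-\tau}b)$. On the next unit
interval, which ends at $\tau_1$, interpolate linearly to $Jk$. Put
\[
V_\tau=\int g\,\wick{\vp_{\kappa_\tau}^4}\,d\vol_t,\qquad
W_\tau=\partial_\tau V_\tau .
\]
Thus $V_0=0$, $V_{\log K}=\alpha U_K$ and $V_{\tau_1}=V$. The vertex $W_\tau$
has scale $L=\min(e^\tau,\La)$ and a shell leg. Define $X_\tau$ by
\eqref{E:X}, and let
\[
c_\tau=\langle\Omega,i[V_\tau,X_\tau]\Omega\rangle,\qquad
e(t)=\int_0^{\tau_1}c_\tau\,d\tau .
\]
None of these objects depends on $K$, $G$ or $j$.

\begin{Prop}\label{P:dress}
Let $K\le K_0\le\La$, let $\eta>0$ be fixed, and consider times at which
\begin{equation}\label{E:small}
\bar\alpha\,(\rho/K_0)^{1/2}\La^{3\eta}\lesssim1 .
\end{equation}
Let $\Pi$ be the projection onto $\cN\le\La^\eta$. There is a smooth family
of unitaries $D(t)$ on the range of $\Pi$, independent of $j$, such that
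\begin{equation}\label{E:dress}
D^*\Pi(H-e-i\partial_t)\Pi D=
\Pi(H_0+\alpha U_{K_0})\Pi+e_0+R-i\partial_t+B .
\end{equation}
Here $e_0$ is a real function with $|\partial_t^ie_0|\lesssim K_0$, the
operators $B$ and $(1-\Pi)H\Pi$ are negligible on tame vectors, $R$ is
self-adjoint, and for all $n,i$
\begin{equation}\label{E:DR}
\begin{split}
\|\cN^n(\partial_t^iD^{\pm1})\cN^{-n}\|&\lesssim\La^{3i\eta},\\
\|\cN^n(\partial_t^iR)\cN^{-n}\|&\lesssim
(\bar\alpha\rho+K^{1/2})\La^{3(i+1)\eta}.
\end{split}
\end{equation}
\end{Prop}
\begin{proof}
Let $\widehat X_\tau=\Pi X_\tau\Pi$. Solve
$\partial_\tau D_\tau=i\widehat X_\tau D_\tau$ with $D_\tau=1$ at
$\tau_0=\log K_0$, and put $D=D_{\tau_1}$. The main point is that this flow
creates few particles, although its generator is quartic. We claim that
\begin{equation}\label{E:half}
\|\widehat X_\tau\cN^{-1/2}\|\lesssim1 .
\end{equation}
Let $A$ be the part of $X_\tau$ with four annihilators $a'$. By
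Lemma~\ref{L:comm}$(b)$ and \eqref{E:small}, both $X_\tau-A-A^*$ and
$[A,A^*]$ have norm $\lesssim1$ on the range of $\Pi$. Fix $\delta>0$. After
a negligible change, which removes the low frequencies of the shell leg, $A$
lowers $\cN$ by at least $\La^{-\delta}$. For $x\le\La^\eta$ we then have
\[
\|A\,1_{\cN\le x}\|^2\le\|A^*1_{\cN\le x-\La^{-\delta}}\|^2\le
\|A\,1_{\cN\le x-\La^{-\delta}}\|^2+\|[A,A^*]\Pi\| .
\]
Iteration gives $\|A\,1_{\cN\le x}\|^2\lesssim x$, and \eqref{E:half}
follows.

By \eqref{E:half} and {\bf F1}, for positive $n\in\frac12\mathbb N$,
\[
\bigl|\partial_\tau\|\cN^nD_\tau\psi\|^2\bigr|\lesssim
\|\cN^nD_\tau\psi\|\,\|\cN^{n-1/2}D_\tau\psi\| .
\]
Since $\tau_1\lesssim1$, induction on $n$ gives the first bound in
\eqref{E:DR} for $i=0$. It holds for the flow between any two values of
$\tau$. The case $i>0$ follows from Duhamel's formula, because
$\nn{\partial_t^iX_\tau}\lesssim1$.

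The flow preserves the domain of $H_0$, since
$[d\Gamma(h^>),\widehat X_\tau]$ is bounded. The $\tau$-derivative of
$D_\tau^*\Pi(H_0+V_\tau-i\partial_t)\Pi D_\tau$ is
\[
D_\tau^*\bigl(\Pi W_\tau\Pi+i[\Pi(H_0+V_\tau)\Pi,\widehat X_\tau]
+\partial_t\widehat X_\tau\bigr)D_\tau .
\]
Remove the inner projections from the commutator. By {\bf F1} and {\bf F4},
the error has norm $O(\La^C)$ and vanishes on $\cN<\La^\eta-8$, so it is
negligible on tame vectors. The same applies to $(1-\Pi)H\Pi$. Using
\eqref{E:homol} and integrating over $\tau$, we obtain \eqref{E:dress} with
$e_0=-\int_0^{\tau_0}c_\tau\,d\tau$ and
\[
R=D^*\Pi Y\Pi D+\int_{\tau_0}^{\tau_1}D_\tau^*\Pi
\bigl(W_\tau^\circ+i[V_\tau,X_\tau]-c_\tau+\partial_tX_\tau\bigr)
\Pi D_\tau\,d\tau .
\]
The remaining bounds follow from Lemma~\ref{L:comm} and \eqref{E:Y}.
\end{proof}

\section{Propagation of Low Energy}

We say that a vector $\psi$ has \emph{low energy} if
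$\|(1+H_*)^n\psi\|\lesssim1$ for all $n$. Our a priori bound is the
following.

\begin{Thm}\label{T:apriori}
Let $\psi$ have low energy. There is a smooth function $\Psi(t)$ with values
in the domain of $H_0$ such that $\Psi(t_{\rm in})=\psi$, the vector
$(i\partial_t-H+e)\Psi$ is negligible uniformly in $t$, and
\begin{equation}\label{E:apriori}
\sup_t\|(1+N)^n\partial_t^l\Psi\|\lesssim1\qquad\text{for all }n,l .
\end{equation}
The same holds with $t_{\rm out}$ in place of $t_{\rm in}$.
\end{Thm}

We call such a $\Psi$ a \emph{low energy solution}. By Duhamel's formula and
the last remark in Section~2, it differs negligibly from the exact solution
of the regularized Schr\"odinger equation, apart from a phase which is
independent of $\psi$ and $j$. This also shows that the form of the large
field truncation is immaterial.

For the proof we need a weaker notion. An \emph{approximate solution for the
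weight} $\cN$ is a function $\Psi$ as in the theorem, defined on a
subinterval and without prescribed initial value, for which
\eqref{E:apriori} is replaced by $\|\cN^n\partial_t^l\Psi\|\lesssim K^l$.

\begin{Lemma}\label{L:cont}
Let $K=\La^\theta$ with $0<\theta\le1/100$. Assume that one of the following
conditions holds on $[t_1,t_2]$:
\begin{itemize}
\item[(I)] $G=1$ and $\alpha\le K^{-2}$;
\item[(II)] $G>1$, $\alpha\ge K^{-1/2}$ and
$\exp\int\dot\alpha_+/\alpha\,dt\lesssim1$;
\item[(III)] $G=1$, $\alpha\le K^{-1/100}$ and $\dot\alpha\le0$.
\end{itemize}
Let $\zeta$ rise from $0$ near $t_1$ to $1$, with all derivatives
$\lesssim1$, and let $\Psi_0$ be an approximate solution on the support of
$1-\zeta$. Then there is an approximate solution on $[t_1,t_2]$ which agrees
with $\Psi_0$ near $t_1$.
\end{Lemma}
\begin{proof}
Apply Proposition~\ref{P:dress} with $K_0=K$ and $\La^\eta=K^{1/1000}$. In
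each of the three cases \eqref{E:small} holds and
$\bar\alpha\rho\lesssim K^{99/100}$. Hence $R$ and $\partial_tR$ are $O(K)$,
and $\partial_t^iR=O(K^i)$, in all the weighted norms of \eqref{E:DR}. Put
\[
\cE=\Pi(H_0+\alpha U_K)\Pi+e_0+R,\qquad f=i\dot\zeta D^*\Pi\Psi_0 ,
\]
and solve $i\dot\Phi=\cE\Phi+f$ with $\Phi=0$ near $t_1$. We shall prove
\begin{equation}\label{E:Phi}
\|\cN^n\partial_t^l\Phi\|\lesssim K^l .
\end{equation}
By \eqref{E:dress}, $\Psi=(1-\zeta)\Psi_0+D\Phi$ then has the required
properties. Note that $f$ satisfies the bounds \eqref{E:Phi}.

\emph{Step 1: bounds on $\cE$.} Adding a constant $E_1\lesssim K$ to $\cE$
multiplies $\Phi$ and $f$ by $e^{-iE_1t}$, which does not affect
\eqref{E:Phi}. Choose $E_1$ to be a large multiple of $K+E_0$ plus the
suprema of $|e_0|$, $|\dot e_0|$, $\|R\|$ and $\|\dot R\|$. On the range of
$\Pi$, Lemma~\ref{L:stab} then gives
\[
\cE\ge\tfrac12H_0+\alpha U^++\tfrac12E_1 .
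\]
All terms of $\dot\cE$ are bounded by $C\cE$, except possibly
$\dot\alpha U_K$. In case (I) this term is bounded by $C\cE$ as well, because
$\|\Pi U_K\Pi\|\lesssim K^2\La^{3\eta}$ by Lemma~\ref{L:block}. In the other
cases $\dot\alpha U_K\le\dot\alpha_+U^++C\cE$. Therefore
\begin{equation}\label{E:gron}
\dot\cE\le\gamma(t)\,\cE,\qquad \gamma\ge0,\qquad
\exp\int\gamma\,dt\lesssim1 .
\end{equation}
In the same way $|\alpha^{(i)}|\lesssim\alpha+\La^{-1}$ gives
$\pm\partial_t^i\cE\lesssim K^{i-1}\cE$ for all $i\ge1$.

\emph{Step 2: time derivatives.} Write $\|\cdot\|_+$ for the norm defined by
the form $\cE(t)$ and $\|\cdot\|_-$ for its dual. The function
$\Phi_l=\partial_t^l\Phi$ solves
\[
i\dot\Phi_l=\cE\Phi_l+r_l,\qquad
r_l=\partial_t^lf+\sum_{i=1}^l\binom li(\partial_t^i\cE)\Phi_{l-i}.
\]
Suppose that $\|\Phi_{l'}\|_+\lesssim K^{l'+1/2}$ for $l'<l$. Then $r_l$ and
$r_l'=\dot r_l-l\dot\cE\Phi_l$ have $\|\cdot\|_-\lesssim K^{l+1/2}$. The
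equation gives
\[
\frac d{dt}\Bigl(\|\Phi_l\|_+^2+2\Re\langle\Phi_l,r_l\rangle\Bigr)=
(2l+1)\langle\Phi_l,\dot\cE\Phi_l\rangle+2\Re\langle\Phi_l,r_l'\rangle .
\]
Only the upper bound \eqref{E:gron} is needed for the first term on the
right. Gronwall's inequality yields $\|\Phi_l\|_+\lesssim K^{l+1/2}$, and so
\begin{equation}\label{E:time}
\|\partial_t^l\Phi\|\lesssim K^l\qquad\text{for all }l .
\end{equation}
The form domain does not depend on time, and the computation applies to the
compressions of the equation to finite dimensional subspaces of it. Passing
to the limit proves the existence and smoothness of $\Phi$, together with
these bounds.

\emph{Step 3: particle numbers.} Let $Q=H_0+\alpha U_K+E_1$. We claim that
\begin{equation}\label{E:agmon}
K\cN\lesssim Q,\qquad \|[\cN,[\cN,Q]]\,\cN^{-2}\|\lesssim K .
\end{equation}
For $G=1$ we have $K\cN\le K+H_*$. For $G>1$ there is an additional term
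$G^3\|1_{b<G}\,q\|^2$. By Lemma~\ref{L:stab} it is at most
$C(G^5+\alpha U^++G^8/\alpha)$, and $G^8/\alpha\le CK$ in case (II). This
proves the first claim. The second holds for $H_0$ by {\bf F4} and {\bf F1}.
A block of $U_K$ with largest frequency $\ell\le K$ has norm
$\lesssim K^2/\ell$. Each commutator with $\cN$ applies $\pm\mathsf n$ to one
leg and gains a factor $\ell/K$. This proves the second claim.

Now use the identity
\[
\langle\cN^n\Phi,Q\cN^n\Phi\rangle=\Re\langle\cN^{2n}\Phi,Q\Phi\rangle
-\tfrac12\langle\Phi,[\cN^n,[\cN^n,Q]]\Phi\rangle
\]
for an integer $n\ge1$. Together with \eqref{E:agmon}, {\bf F1} and the
equation for $\Phi$, it gives
\begin{equation}\label{E:mom}
\|\cN^{n+1/2}\Phi\|^2\lesssim\|\cN^n\Phi\|
\bigl(\|\cN^n\Phi\|+K^{-1}\|\cN^n\dot\Phi\|+1\bigr).
\end{equation}
Consider any time interval of length $1/K$, extending $\Phi$ by zero to the
left if necessary, and rescale it to unit length. Let $\mathsf A$ be the
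$L^2$ norm of $\cN^{n+1/2}\Phi$ over it. This is finite, since $\cN$ is
bounded on the range of $\Pi$. Put $l=2n+1$. Extend by a higher order
reflection, and apply H\"older's inequality in the time frequency and in the
spectrum of $\cN$. With \eqref{E:time} we obtain
\[
\|\cN^n\Phi\|_{H^1}\le C\mathsf A^{1-1/l}\|\Phi\|_{H^l}^{1/l}
\lesssim\mathsf A^{1-1/l}.
\]
Thus \eqref{E:mom} implies
$\mathsf A^2\lesssim\mathsf A^{2-2/l}+\mathsf A^{1-1/l}$, and hence
$\mathsf A\lesssim1$. The same interpolation now bounds every norm
$\|\cN^n\Phi\|_{H^{l}}$, with $n$ and $l$ arbitrary. Sobolev embedding on the
unit interval gives \eqref{E:Phi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:apriori}]
Before the interaction begins, the free solution satisfies
\eqref{E:apriori}. For each $\theta_1>0$, case (I) with
$K_1=\La^{\theta_1}$ continues it until $\alpha$ reaches $K_1^{-2}$. Let
$\theta_1$ tend to zero sufficiently slowly as $\La\to\infty$. By this
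diagonal argument and {\bf F3} we obtain a number $K_1\lesssim1$ and a
function which has all the properties required in the theorem, up to the time
when $\alpha=K_1^{-2}$. If there is no such time, we are done.

Otherwise fix a small $\theta$ and put $K=\La^\theta$. We apply case (II),
starting where $\alpha=\frac12K_1^{-2}$, and take for $\zeta$ a function of
$K_1^2\alpha$ during the transition. Its derivatives are $\lesssim1$ by
\eqref{E:alpha}. Moreover
$\exp\int\dot\alpha_+/\alpha\le CK_1^2\lesssim1$, and {\bf F3} allows the
change of weight. This continues the solution until $\alpha$ has fallen to
$K^{-1/2}$.

While $\alpha$ falls from $2K^{-1/2}$ to $K^{-1/2}$, we pass in the same way
to case (III), with $K^2$ in place of $K$. Again {\bf F3} allows the change
of weight, and we reach $t_{\rm out}$. We have now obtained
\eqref{E:apriori} with $K^{C(n+l)}$ on the right. A second diagonal argument,
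with $\theta\to0$, removes this factor. The assumptions are symmetric under
time reversal, which gives the last statement.
\end{proof}

\section{Removal of the Cutoff and Renormalization}

Throughout this section $K=G=1$, so that $\cN=1+N$.

\subsection{Variation of the regularization}
We differentiate \eqref{E:S} in two ways.

The first is with respect to $\log\La$. The derivative of $\vp_\La$ is then
$\vp_\kappa$ with a shell leg $\kappa$. The principal symbol of $\kappa$ is
$\mathsf a(t,x,\xi/\La)$ times that of $k$, where
$\mathsf a=-|\xi|\chi'(|\xi|)$.

The second is with respect to $\sigma\in[0,1]$, for the Cauchy temporal
functions $t_\sigma=t+\sigma f$ with $f=t'-t$ as in {\bf S2}. The coupling
$g$ is admissible for all of them, uniformly in $\sigma$, so it suffices to
describe the derivative at $\sigma=0$. The variation of the time ordering
does not contribute. It produces only commutators of the interaction at two
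points of one leaf, and these vanish. To first order, the leaf through
$(t,x)$ is the graph of $y\mapsto t+\sigma(f(t,x)-f(t,y))$. At a fixed
space-time point we therefore have
\[
\partial_\sigma\vp_\La=[f,J]\,\partial_t\vp+
\bigl(fJ'[\dot\gamma]-J'[f\dot\gamma]\bigr)\vp ,
\]
where $J'[\cdot]$ is the derivative of $J$ with respect to the metric. For
every metric, $J$ is microlocally equal to $1$ near the zero section and to
$0$ at high frequency. Since $\partial_t\vp=\dot kq+khp$, the right side is
again $\vp_\kappa$ with a shell leg $\kappa$. The second term has vanishing
principal symbol, and the first gives a function $\mathsf a$ which is odd in
$\xi$.

In both cases the derivative of $\langle\psi',S_\La\psi\rangle$ is $-i$ times
the time integral of a matrix element of the derivative of the interaction.
It is taken between the exact solutions with data $\psi'$ at $t_{\rm out}$
and $\psi$ at $t_{\rm in}$. The derivative of the interaction is bounded by
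$C\La^C(1+N)^{1/2}$. The same bound for the commutator of $N$ with the
interaction shows that $\langle N\rangle=O(\La^C)$ along exact solutions. If
the data have low energy, we may therefore replace the exact solutions by low
energy solutions $\Psi',\Psi$ and then drop the truncation. The term
$j\vp_\kappa$ is negligible, as $j$ is smooth. Apart from a real number, the
inserted operator is then $W+W_2$, where
\begin{equation}\label{E:ins}
\begin{split}
W&=4\int g\,\wick{\vp_\La^3\vp_\kappa}\,d\vol_t,\\
W_2&=\int\Bigl(2\mu\,\wick{\vp_\La\vp_\kappa}+
\epsilon\,\frac3{\pi^2}g^2\,\wick{\vp_\La^2}\Bigr)d\vol_t .
\end{split}
\end{equation}
Here $\epsilon=1$ in the first case and $\epsilon=0$ in the second. We define
$X$ and $W^\circ$ from this $W$ by \eqref{E:X}, with $L=\La$.

\subsection{The insertion is a number}
Fix a small $\theta>0$, and let $K_i$, $i=0,\dots,4$, be a power of two
comparable with $\La^{(i+1)\theta}$. We first show that the high modes are in
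the same state for all low energy solutions.

\begin{Lemma}\label{L:high}
Fix a time $t$. Let $B$ be a symmetric polynomial of degree at most six in
the modes $b\ge K_3$, independent of $j$ and with $\nn B\lesssim1$. There is
a real number $c_B$, independent of $j$, such that all low energy solutions
satisfy
\[
\langle\Psi',B\Psi\rangle=c_B\langle\Psi',\Psi\rangle+O(K_0^{-1/3}).
\]
\end{Lemma}
\begin{proof}
Apply Proposition~\ref{P:dress} with the present $K_0$ and
$\eta=\theta/100$. We write $\approx$ for equality of vectors up to an error
$\lesssim K_0^{-1/2}$. The vector $\Phi=D^*\Pi\Psi$ is tame, and $\Pi$
commutes with $H_0$. By \eqref{E:dress} and \eqref{E:apriori},
$\langle\Phi,(H_0+\alpha U_{K_0})\Phi\rangle\lesssim K_0$.
Lemma~\ref{L:stab} then gives $\langle\Phi,H_*\Phi\rangle\lesssim K_0$. Hence
$\Phi\approx\Phi_<\otimes\Omega$, where the first factor belongs to the modes
$b<K_1$.

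Split the flow at $\tau=\log K_2$, so that $D=D_+D_-$. By
Lemma~\ref{L:comm}$(b)$, the commutator of two generators acts on tame
vectors as a number, up to $\approx$. Therefore $D_-^*\widehat X_\tau D_-$
acts as $\widehat X_\tau$ plus a real number. By Duhamel's formula,
$D_+D_-\Phi\approx e^{i\vartheta}D_-D_+\Phi$ with $\vartheta$ independent of
$\Phi$.

In the generator of $D_+$, discard all terms with a frequency below $K_1$,
and let the projection $\Pi$ count only the modes $b\ge K_1$. This defines a
unitary $D^\sharp$ on these modes. By Lemma~\ref{L:comm}$(d)$ it agrees with
$D_+$ on tame vectors, up to $\approx$. In the same way $D_-$ may be replaced
by a unitary $D^\flat$ on the modes $b<K_3$. Thus
\[
\Psi\approx e^{i\vartheta}D^\flat(\Phi_<\otimes D^\sharp\Omega),
\]
and likewise for $\Psi'$. Finally, on tame vectors $B$ differs negligibly
from its compression $\widehat B$ to at most $\La^\eta$ particles in the
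modes $b\ge K_3$. This operator has norm $\lesssim\La^{3\eta}$ and commutes
with $D^\flat$. The claim holds with
$c_B=\langle D^\sharp\Omega,\widehat BD^\sharp\Omega\rangle$.
\end{proof}

The next lemma contains the only graph that we have to compute.

\begin{Lemma}\label{L:sunset}
Let $Z_2$ be the sum of $W_2$ and the triple contraction in $i[V,X]$. If
$\theta$ is small, the part of $Z_2$ with both frequencies below $K_4$ has
$\nn\cdot=O(\La^{-c})$.
\end{Lemma}
\begin{proof}
The first term of $W_2$ is negligible at these frequencies, and so are the
triple contractions in which the shell leg is not contracted. The others are
integrals over $s$, and over the positions $x,y$ of the two vertices, of
$F(\La s)$ times three two-point functions. Each of these is $O(\La)$. The
one containing the shell leg decreases rapidly in $\La\,d(x,y)$ for
$d(x,y)\gg|s|$. We may therefore restrict the integral to
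$|s|,\,d(x,y)\le C\La^{-1+\delta}$, with a small fixed $\delta$.

In this region the frequencies below $\La^{3/4}$ contribute $O(\La^{3/4})$ to
each two-point function, by \eqref{E:bern}. On the higher frequencies the
symbolic calculus applies, and $e^{-ish}$ has the leading symbol
$e^{-is\nu|\xi|}$. Thus each two-point function equals its massless
Minkowskian counterpart, for the metric and the symbols frozen at $(t,x)$, up
to $O(\La^{3/4+C\delta})$. The integral changes by $O(\La^{-1/4+C\delta})$.
In the uncontracted leg and in the coefficients we may replace $(s,y)$ by
$(0,x)$ at a smaller cost. Passing from these pointwise bounds to the norm of
the kernel costs a factor $K_4^C$.

There are $4\cdot12\cdot3!=288$ contractions. Moreover
$\int F(\La s)e^{iEs}ds=i/E$ for $|E|\ge c_0\La/10$, so the two orders in the
commutator together give $-2\Re\mathsf a/E$. The lapse disappears when we
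pass to proper time. Up to $O(\La^{-c})$, the triple contraction is therefore
the low frequency part of $\int\mathsf b\,g^2\wick{\vp_\La^2}\,d\vol_t$, with
\[
\mathsf b=-576\int\chi(|\xi_1|)^2\chi(|\xi_2|)^2\chi(|\xi_3|)
\Re\mathsf a(\xi_3)\,\frac{d\varsigma}E,\qquad
d\varsigma=\frac{d^2\xi_1\,d^2\xi_2}{(2\pi)^4\,8|\xi_1||\xi_2||\xi_3|}.
\]
Here $\xi_1+\xi_2+\xi_3=0$ and $E=\sum|\xi_i|$. If $\mathsf a$ is odd, then
$\mathsf b=0$.

If $\mathsf a=-|\xi|\chi'(|\xi|)$, then $\mathsf b$ is $-96$ times the
integral, against $d\varsigma/E$, of the derivative of
$\prod\chi(e^{-\tau}|\xi_i|)^2$ at $\tau=0$. The measure $d\varsigma/E$ is
dilation invariant. Integration along rays shows that the result is the same
for every cutoff function which falls from $1$ at the origin to $0$ at
infinity. With the cutoff function $e^{-E}$ it becomes
\[
\int e^{-E}d\varsigma=\int_{\mathbb R^2}
\frac{d^2y}{(4\pi)^3(1+|y|^2)^{3/2}}=\frac1{32\pi^2}.
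\]
Thus $\mathsf b=-3/\pi^2$, which cancels the second term of $W_2$.
\end{proof}

\begin{Prop}\label{P:ins}
Let $\partial$ be either of the two derivatives. There are $c>0$ and a real
number $\vartheta'$, depending measurably on $\La$ and $\sigma$ and not on
$j$, such that all $\psi,\psi'$ of low energy satisfy
\[
\partial\langle\psi',S_\La\psi\rangle=
-i\vartheta'\langle\psi',S_\La\psi\rangle+O(\La^{-c}).
\]
\end{Prop}
\begin{proof}
The function $\langle\Psi',X\Psi\rangle$ vanishes at $t_{\rm in}$ and
$t_{\rm out}$. Up to a negligible term its derivative is
$\langle\Psi',(i[H,X]+\dot X)\Psi\rangle$. By \eqref{E:homol} we may thus
replace $W+W_2$ under the time integral by
\[
W^\circ+\dot X+i[V,X]+i[Y,X]+W_2 .
\]
The full contraction in $i[V,X]$ is a real number. By
Lemma~\ref{L:comm}$(b)$ we have $\nn{[Y,X]}\lesssim\La^{-1/2}$. In $W^\circ$,
in $\dot X$, and in the single and double contractions, the terms with a
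frequency below $K_3$ are $\lesssim(K_3/\La)^{1/2}$, by
Lemma~\ref{L:comm}$(d)$. In $Z_2$, the terms with one frequency below $K_3$
and the other at least $K_4$ are $\lesssim K_0^{-1/2}$. Those with both
frequencies below $K_4$ are covered by Lemma~\ref{L:sunset}. What is left
satisfies the assumptions of Lemma~\ref{L:high}. Finally,
$\langle\Psi',\Psi\rangle$ is constant in time up to a negligible error.
\end{proof}

\subsection{Convergence}
\begin{proof}[Proof of {\bf S1} and {\bf S2}]
There is $\theta>0$ such that, for large $\La$, Proposition~\ref{P:ins} holds
with error at most $\La^{-c/2}$ for all unit vectors $\psi,\psi'$ in the
spectral subspace $H_*\le\La^\theta$. Otherwise we could choose
counterexamples with $\La\to\infty$ and $\theta\to0$, and these would have
low energy.

Let $\vartheta_\La$ be a primitive of $\vartheta'$ with respect to $\log\La$,
and put $\tilde S_\La=e^{i\vartheta_\La}S_\La$. Let $\psi$ be a fixed vector
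in the domain of all powers of $H_*$, and let $\La\le\La'\le2\La$. The
component of $(\tilde S_{\La'}-\tilde S_\La)\psi$ in $H_*\le\La^\theta$ is
then $O(\La^{-c/2})$. At $t_{\rm out}$ the Hamiltonian is free, so
Theorem~\ref{T:apriori} gives $\|H_*\Psi(t_{\rm out})\|\lesssim1$. The
remaining component is therefore $\lesssim\La^{-\theta}$. With a new $c>0$,
\begin{equation}\label{E:rate}
\|(\tilde S_{\La'}-\tilde S_\La)\psi\|\le C\La^{-c}.
\end{equation}
Summation over dyadic $\La$ proves strong convergence. The same argument,
with the direction of time reversed, applies to the adjoints. Hence the limit
is unitary, which proves {\bf S1}. Integration of Proposition~\ref{P:ins}
over $\sigma$ proves {\bf S2}.
\end{proof}

\subsection{The perturbation series}
\begin{proof}[Proof of {\bf S3}]
Let $F_\La(\lambda)$ be the first quotient in {\bf S3}. Since \eqref{E:rate}
is uniform in $\lambda$, the denominator stays away from zero on some
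interval $[0,\lambda_0]$ for large $\La$. On this interval $F_\La$ converges
uniformly, at the rate $\La^{-c}$, to the second quotient $F$. We claim that
for every $\theta\in(0,1)$ and every $n$
\begin{equation}\label{E:lambda}
\|\partial_\lambda^nF_\La(\lambda)\|\lesssim1\qquad\text{for }
0\le\lambda\le\La^{-\theta}.
\end{equation}

For such $\lambda$, Proposition~\ref{P:dress} applies with $K_0=1$ and
$\eta=\theta/10$. The dressed Hamiltonian is $H_0+R(\lambda)$, and $H_0$
commutes with $N$. The operator $R(0)$ is the compression of a linear field,
and $R(\lambda)-R(0)$ is $\lesssim\lambda\La^{6\eta}$ in the weighted norms.
The dressed evolution therefore preserves tameness. Each
$\lambda$-derivative of $D$ or $R$ costs at most a factor $(1+N)^3$. By
Duhamel's formula, the resulting approximate solution has tame
$\lambda$-derivatives of all orders.

This solution differs negligibly from the exact one, multiplied by a phase
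which cancels in the quotient. The $\lambda$-derivatives of the exact
solution and of the phase are polynomially bounded in $\La$, by the Dyson
series. By interpolation, the derivatives of the difference are negligible as
well. This proves \eqref{E:lambda}.

For $\La\le\La'\le2\La$, the function $F_{\La'}-F_\La$ is $O(\La^{-c})$ on
$[0,(2\La)^{-\theta}]$ and satisfies \eqref{E:lambda} there. By Taylor's
formula of high order, its $n$th coefficient at $0$ is
$O(\La^{-c+n\theta})$. We take $\theta\le c/2n$ and find that the
coefficients of $F_\La$ converge, at the rate $\La^{-c/2}$, to vectors $f_n$.
The truncation affects them only negligibly, by the last remark in
Section~2. Now put $\La=\lambda^{-r}$ with $r$ large, and use
\eqref{E:lambda} with $\theta=1/r$. We obtain
$F(\lambda)-\sum_{l\le n}\lambda^lf_l=O(\lambda^{n+1/2})$ for every $n$.
\end{proof}

For $j=0$ the coefficient of first order is
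$-i\int g\,(\wick{\vp^4}+6w\wick{\vp^2})\,d\vol\;\psi$. In particular the
interaction survives the limit.

\section{Causal Factorization}

The regularized interaction has a small but positive range. We show that this
does not allow signals to leave the light cone in the limit. The a priori
bound is not needed here.

Call $v(x,z)$ a \emph{potential} if it is $\chi(\La^{-3/5}z)$ times a real
quartic polynomial in $z$ whose $n$th coefficient is a measurable function of
$x$ of size $O(\La^{3(4-n)/5})$. The functions \eqref{E:v} are potentials.
Write $S[v]$ for the operator \eqref{E:S}.

\begin{Prop}\label{P:causal}
Let $v_1,v_2,u$ be potentials. Assume that $u$ vanishes for $x$ outside a
fixed compact set $\mathcal C$, and that $v_1=v_2$ for $x$ in a fixed
neighbourhood $\mathcal O$ of $J^-(\mathcal C)$. Then
\[
\bigl\|S[v_1]^{-1}S[v_1+u]-S[v_2]^{-1}S[v_2+u]\bigr\|
\]
is negligible.
\end{Prop}
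\begin{proof}
Let $\vp^v(x)$ be the Heisenberg field which corresponds to $\vp_\La(x)$ for
the interaction $v$. It satisfies
\[
\vp^v(x)=\vp_\La(x)+\int_{t(y)<t(x)}E_\La(x,y)\,
\partial_zv(y,\vp^v(y))\,d\vol(y),
\]
where $E_\La(x,y)=i[\vp_\La(y),\vp_\La(x)]$. Moreover,
\[
\partial_sS[v+su]=-iS[v+su]\int u(x,\vp^{v+su}(x))\,d\vol(x).
\]
For self-adjoint $A,B$ with bounded difference we have
$\|f(A)-f(B)\|\le\|A-B\|\int|\xi\widehat f(\xi)|\,d\xi$. This constant is
polynomially bounded for $f=u(x,\cdot)$, and it is $O(\La^{6/5})$ for
$f=\partial_zv(y,\cdot)$. It therefore suffices to show that
\[
\delta(x)=\|\vp^{v_1+su}(x)-\vp^{v_2+su}(x)\|
\]
is negligible on $\mathcal C$. The integral equation shows that
$\delta=O(\La^C)$ everywhere.

Put $r=\La^{-9/10}$. The kernel $E_\La(x,y)$ in the integral vanishes unless
$y$ can be reached from $x$ by a jump of length at most $r$ within a leaf, a
past directed causal curve, and a second such jump. Let $\mathcal C_n$ be the
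set reached from $\mathcal C$ by $n$ of these moves. For
$n\le\La^{4/5}$ the total length of the jumps tends to zero. By the
Arzel\`a--Ascoli theorem, limits of such broken curves are causal. Hence
$\mathcal C_n\subset\mathcal O$ for all these $n$, once $\La$ is large.

The kernel $J(x,\cdot)$ has $H^{-1}$ norm $\lesssim1$. By the energy estimate
for the Klein--Gordon equation, $E_\La(x,\cdot)$ has $L^2$ norm $\lesssim1$
on each leaf. On the leaf at time distance $s'$ from $x$ it is supported in a
disc of radius $C(s'+r)$, so its $L^1$ norm there is $\lesssim s'+r$. With
$\gamma=\La^{7/10}$ we find
\[
\La^{6/5}\int_{t(y)<t(x)}|E_\La(x,y)|\,e^{-\gamma(t(x)-t(y))}d\vol(y)
\lesssim\La^{6/5}(\gamma^{-2}+r\gamma^{-1})\lesssim\La^{-1/5}.
\]
Let $\delta_n$ be the supremum of $e^{-\gamma t}\delta$ over $\mathcal C_n$.
The integral equation gives $\delta_n\le\frac12\delta_{n+1}$ as long as
$\mathcal C_{n+1}\subset\mathcal O$. On $\mathcal C$ we obtain
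$\delta\le C\La^Ce^{C\La^{7/10}}2^{-\La^{4/5}}$, which is negligible.
\end{proof}

\begin{proof}[Proof of {\bf S4}]
The potential $v_f$ in \eqref{E:v} depends pointwise on $f=(g,j)$, and the
supports of $f_1$ and $f_3$ are disjoint. Hence
\[
u:=v_{f_1+f_2+f_3}-v_{f_1+f_2}=v_{f_2+f_3}-v_{f_2}
\]
is supported in $\supp f_3$. Apply Proposition~\ref{P:causal} with
$v_1=v_{f_1+f_2}$ and $v_2=v_{f_2}$, and pass to the limit by {\bf S1}. The
four phases $\vartheta_\La$ cancel if $g_1=0$ or $g_3=0$.
\end{proof}

This completes the proof of Theorem~\ref{T:S}.

\section{The Locally Covariant Net of Observables}

We now fix $\lambda>0$ and allow arbitrary globally hyperbolic space-times
$M$ of dimension three. As in \cite{BF}, the interacting field is described
by relative $S$-matrices. We have to show that these do not depend on any
auxiliary choice.

\begin{Def}
A \emph{completion} of a compact set $\mathcal C\subset M$ consists of
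\begin{itemize}
\item[$(i)$] an open causally convex neighbourhood $\mathcal O$ of
$\mathcal C$, identified isometrically and with its time orientation with a
causally convex open subset of a spatially compact space-time $M'$;
\item[$(ii)$] a Cauchy temporal function $t$ on $M'$ and a pure quasi-free
Hadamard state;
\item[$(iii)$] an admissible coupling $g=\alpha(t)\le\lambda$, with
$\alpha=\lambda$ on an open interval containing $t(\mathcal C)$.
\end{itemize}
For real test functions $j$ with support in $\mathcal C$ we put
$\mathsf s(j)=S(g,0)^{-1}S(g,j)$.
\end{Def}

The phases in {\bf S1} cancel in $\mathsf s(j)$. Completions always exist.
Write $M=\mathbb R\times\Sigma$, and choose a relatively compact, causally
convex neighbourhood $\mathcal O$ of $\mathcal C$ inside a slab $|t|<T$. The
part of the closed slab which is causally related to $\overline{\mathcal O}$
projects into the interior of a compact subsurface of $\Sigma$. It suffices
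to embed this subsurface into a closed surface and to extend $\nu$ and
$\gamma_t$.

\begin{Lemma}\label{L:extend}
Let $M'$ be spatially compact, with a Cauchy temporal function $t$. Let
$\mathcal Q$ be compact and causally convex, and let $\tau$ be a temporal
function defined near $\mathcal Q$. Then there is a Cauchy temporal function
on $M'$ which equals $\tau$ near $\mathcal Q$ and is a reparametrization of
$t$ outside a compact set.
\end{Lemma}
\begin{proof}
A point $p\notin\mathcal Q$ lies outside $J^-(\mathcal Q)$ or outside
$J^+(\mathcal Q)$. It is therefore separated from $\mathcal Q$ by a smooth
space-like Cauchy surface, which is a level set of a Cauchy temporal
function. Compose this function with a suitable nondecreasing function. We
obtain a smooth function $u_p$ which vanishes near $\mathcal Q$, is locally
constant outside a compact set, is temporal wherever $du_p\ne0$, and is
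temporal at $p$. Similarly, let $u_0$ be a function of $t$ which vanishes on
a compact slab around $\mathcal Q$, is temporal outside it, and is affine for
large $|t|$.

Let $\zeta$ be a test function, supported in the domain of $\tau$ and equal
to $1$ on a neighbourhood $\mathcal U$ of $\mathcal Q$. By compactness, the
sum $u$ of $u_0$ and finitely many $u_p$ is temporal outside $\mathcal U$.
Then $\zeta\tau+Au$ has the required properties for large $A$.
\end{proof}

\begin{Prop}\label{P:indep}
For any two completions of $\mathcal C$ there is an isomorphism between the
von Neumann algebras generated by the operators $\mathsf s(j)$ which maps
each generator to the corresponding one.
\end{Prop}
\begin{proof}
\emph{Change of the switching function.} Let $\alpha_1,\alpha_2$ be two
choices. Let $\alpha_3$ agree with $\alpha_1$ up to the end of
$t(\mathcal C)$ and with $\alpha_2$ from the beginning of $t(\mathcal C)$ on.
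By time ordering, $\alpha_1$ and $\alpha_3$ give the same
$S(g,0)^{-1}S(g,j)$, while $\alpha_3$ and $\alpha_2$ give the same
$S(g,j)S(g,0)^{-1}$. These two families are conjugate under the unitary
$S(g,0)$.

\emph{Change of the foliation.} Let $t,t'$ be two choices on $M'$, and let
$g'$ be the coupling which belongs to $t'$. Apply Lemma~\ref{L:extend} to
$\tau=t'$ and to a slab of $t'$ which contains $\supp g'$. The resulting
function $t''$ gives the same operators as $t'$. By the first step we may
replace $g'$ by a function of $t''$ which equals $\lambda$ on a very long
interval. It is then also a function of $t$, and $t''$ differs from a
reparametrization of $t$ only on a compact subset of $\{g>0\}$. The operator
\eqref{E:S} is invariant under reparametrization, so {\bf S2} applies.

\emph{Change of the space-time and of the state.} Consider two completions
$M',M''$. We may replace both neighbourhoods by their intersection
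$\mathcal O$. Choose a Cauchy temporal function $\tau$ on each component of
$\mathcal O$, and a switching function $\alpha$ for it, with support
$[t_-,t_+]$. The set
\[
\mathcal Q=J^-(\mathcal C)\cap\{\tau\ge t_-\}\subset\mathcal O
\]
is compact and causally convex. By Lemma~\ref{L:extend}, $\tau$ extends from
a neighbourhood of $\mathcal Q$ to Cauchy temporal functions $t'$ on $M'$ and
$t''$ on $M''$. By the first two steps we may use these functions, with the
couplings $\alpha(t')$ and $\alpha(t'')$.

A past directed causal curve starting in $\mathcal C$ stays in $\mathcal Q$
until $t'$ falls below $t_-$. By Proposition~\ref{P:causal} we may therefore
multiply the potential by the characteristic function of a small
neighbourhood of $\mathcal Q$, without changing the limit $\mathsf s(j)$. The
same holds in $M''$. For large $\La$, the two regularized operators are now
given by the same norm convergent series in the same smeared free fields,
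apart from a negligible difference between the functions $c_\La$. All these
fields are localized in a fixed relatively compact subset of $\mathcal O$.

On such a subset two quasi-free Hadamard states are quasi-equivalent
\cite{Ve}. The proof of this fact needs only that the two-point functions
differ by a smooth kernel and induce the local $H^{1/2}\oplus H^{-1/2}$
topology on Cauchy data, which holds here by Lemma~\ref{L:free}. The
resulting isomorphism of the local von Neumann algebras is normal. It
therefore maps the strong limit $\mathsf s(j)$ in one completion to that in
the other.
\end{proof}

Let $\mathfrak A(M)$ be the $C^*$-algebra generated by unitaries
$\mathsf s(j)$, with $j$ a real test function on $M$, in which the norm of a
polynomial is computed in a completion of any compact set containing the
supports involved. By Proposition~\ref{P:indep} this norm is well defined.

\begin{Thm}[Main Theorem]\label{T:net}
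Let $\iota:M\to M_1$ be an isometric embedding of three-dimensional globally
hyperbolic space-times which preserves the time orientation and has causally
convex image. Then $\mathsf s(j)\mapsto\mathsf s(\iota_*j)$ extends to an
injective homomorphism $\mathfrak A(M)\to\mathfrak A(M_1)$. In this way
$\mathfrak A$ is a locally covariant quantum field theory. The generators
satisfy \eqref{E:causal}, and the algebras of causally disjoint regions
commute.
\end{Thm}
\begin{proof}
A completion of $\iota(\mathcal C)$ becomes a completion of $\mathcal C$ when
its neighbourhood is intersected with $\iota(M)$. Hence the map is isometric,
and it evidently respects composition. The factorization follows from
{\bf S4} with $g_1=g_3=0$. If $j_1$ and $j_3$ have causally disjoint
supports, we apply it in both orders with $j_2=0$ and find
$\mathsf s(j_1)\mathsf s(j_3)=\mathsf s(j_1+j_3)=
\mathsf s(j_3)\mathsf s(j_1)$.
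\end{proof}

Together with {\bf S1} and {\bf S3}, this is the result stated in the
introduction.

\section{Summary and Outlook}

For the quartic interaction in three dimensions, the local $S$-matrices of
causal perturbation theory are the asymptotic expansions of unitary
operators, and the construction of the net proposed in \cite{BF} can be
carried out with these operators on every globally hyperbolic background.
Neither smallness of the coupling nor a Euclidean theory is needed.
Positivity of the interaction enters only through Lemma~\ref{L:stab}.

Some questions remain open. We switch the coupling on and off along Cauchy
surfaces. This suffices for the net, but it leaves the existence of $S(g,j)$
for an arbitrary test function $g\ge0$ undecided. We have not proved the
time-slice property for the algebras generated by the $\mathsf s(j)$ alone,
nor a microlocal spectrum condition for the interacting states. On static
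backgrounds one should identify the net with the one obtained by
Osterwalder--Schrader reconstruction. Finally, the method depends on a power
rate of convergence. It may extend to other stable super-renormalizable
models, but it gives no information on the quartic interaction in four
dimensions.

\end{document}
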